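\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Theorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Zk}{\mathbb Z^k}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\D}{\mathcal D}
\newcommand{\Or}{\mathcal O}
\newcommand{\Ch}{\mathcal C}
\newcommand{\Po}{\mathcal P}
\newcommand{\Tr}{\mathcal T}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathbf v}
\numberwithin{equation}{section}

\begin{document}

\title[Structure of hyperbolic measures]{Algebraic structure of hyperbolic measures for smooth actions of higher rank abelian groups}
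\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be an ergodic invariant measure for a $C^\infty$ action of $\Zk$, $k\ge2$, on a compact manifold, with simple nonzero Lyapunov exponents and distinct Lyapunov hyperplanes. We show that the action is an extension of an action of zero entropy, and that the fibers are finite quotients of compact nilmanifolds which carry Haar measure and are moved by affine maps. The dimension of the manifold is arbitrary and the measure may be singular. The main step is a closed orbit theorem for a measurable action of a nilpotent group.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to carry over to nonlinear actions of higher rank abelian groups the structure theorem for invariant measures which is known for linear ones. For commuting automorphisms of a torus that theorem says, under suitable higher rank assumptions, that an ergodic invariant measure is an extension of a measure of zero entropy by Haar measures on translates of subtori. It goes back to Katok and Spatzier \cite{KS}. Its definitive form is due to Einsiedler and Lindenstrauss \cite{EL}, and Wang \cite{W} treats nilmanifolds. Whether the factor of zero entropy has to be finite is a version of Furstenberg's problem.

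The nonlinear theory was started by Kalinin and Katok \cite{KK}. Kalinin, Katok and Rodriguez Hertz \cite{KKRH} freed it from topological assumptions. They proved that a measure of positive entropy for a $\Zk$ action on a $(k+1)$-dimensional manifold is absolutely continuous if its Lyapunov exponents are in general position. Katok and Rodriguez Hertz then showed that these actions are measurably algebraic \cite{KRH2}; see \cite{U} for $\R^k$ actions. In arbitrary dimension they proved absolute continuity under a full entropy condition \cite{KRH1}. In all of these theorems every Lyapunov direction carries entropy. For singular measures the available results concern conditional measures on Lyapunov foliations \cite{KKRH,KRH1} and additivity of entropy \cite{BRW}.

Here we describe all measures, singular or not, whose exponents satisfy the condition proposed at the end of \cite[Section 8.3]{KKRH}. Recall that the Lyapunov exponents $\chi_i$ of an ergodic measure are linear functionals on $\R^k$. Their kernels are the Lyapunov hyperplanes, and an element outside of those is called {\em regular}.

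\begin{definition}
An ergodic invariant measure is {\em strongly simple} \cite{KRH1} if its Lyapunov exponents are simple and nonzero and no two of them are proportional. The exponents are {\em in general position} if, moreover, any $k$ or fewer of them are linearly independent.

Let $N$ be a simply connected nilpotent Lie group with a chosen basis of its Lie algebra. An automorphism of $N$ is {\em diagonal} if it is diagonal in this basis. By a {\em crystallographic group} we mean a group of affine maps of $N$ whose linear parts are diagonal with entries $\pm1$ and whose left translations form a lattice in $N$.
\end{definition}

\begin{Theorem}
Let $\mu$ be a strongly simple ergodic invariant measure for a $C^\infty$ action $\alpha$ of $\Zk$, $k\ge2$, on a compact manifold $M$. Then there exist a set of exponents $\{\chi_i\}_{i\in S}$, a simply connected nilpotent Lie group $N$ with a basis $\{X_i\}_{i\in S}$ of its Lie algebra, and an $\alpha$-invariant measurable partition $\Or$ of $M$, with conditional measures $\mu_x$, which have the following properties.
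\begin{enumerate}
\item For a.e.\ $x$ there are a crystallographic group $\Lambda_x$ and a measurable map $\psi_x:N\to M$, depending measurably on $x$, which induces an isomorphism between $\Lambda_x\backslash N$ with Haar measure and $(\Or(x),\mu_x)$.
\item For $g\in\Zk$ and a.e.\ $x$ there is a diagonal automorphism $A$ of $N$ such that $\alpha(g)\circ\psi_x=\psi_{\alpha(g)x}\circ A$.
\item Every element acts on $Y=M/\Or$ with zero entropy, and $Y$ is the Pinsker factor of every regular element. Moreover,
$$h_\mu(\alpha(g))=\sum_{i\in S}\max\{\chi_i(g),0\}\qquad\text{and}\qquad\sum_{i\in S}\chi_i=0.$$
\item Up to a null set, $N$ is a countable union of sets on which $\psi_x$ is bi-Lipschitz. For regular $a$ the vectors $X_i$ with $\chi_i(a)<0$ span the Lie algebra of a subgroup $N_a$. The map $\psi_x$ agrees a.e.\ on $N_a$ with a $C^\infty$ embedding into the stable manifold of $x$ for $\alpha(a)$, and the conditional measure of $\mu$ on that manifold is the image of Haar measure.
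\end{enumerate}
\end{Theorem}

\begin{corollary}\label{cor-finite}
The factor $Y$ is finite if some element of the action is a $K$-automorphism, and also if the exponents $\chi_j$, $j\notin S$, are all negative on some element. Whenever $Y$ is finite, a subgroup of finite index in $\Zk$ preserves each fiber $\Lambda_x\backslash N$ and acts on it by affine maps. For $g$ in this subgroup the numbers $\chi_i(g)$, $i\in S$, and $h_\mu(\alpha(g))$ are logarithms of algebraic units.
\end{corollary}

\begin{corollary}\label{cor-dim}
Suppose that the exponents are in general position, some element has positive entropy, and $\dim M\le 2k+1$. Then $Y$ is finite, so that the action is algebraic in the sense of Corollary \ref{cor-finite}.
\end{corollary}

For $C^\infty$ actions Corollary \ref{cor-dim} extends the arithmeticity theorem of \cite{KRH2} from dimension $k+1$ to dimension $2k+1$. The same statement in dimension $2k+2$ would solve Furstenberg's problem for Cartan actions, see Section \ref{remarks}. Part (4) of the theorem proves, for $C^\infty$ actions of $\Zk$, the conjecture on conditional measures made in \cite[Section 2.1]{KRH1}.

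Conjecture 6 of \cite{KKRH} predicts that a strongly simple measure of positive entropy is absolutely continuous. Taken literally this fails for a trivial reason: one can multiply a Cartan action by an action with a hyperbolic fixed point. The Main Theorem gives the statement which replaces it. In particular $\mu$ is absolutely continuous when $S$ contains all the exponents, and for positive entropy this is forced if no proper nonempty set of exponents has zero sum.

We first show that the flows along those Lyapunov foliations which carry entropy generate a measure preserving action of a nilpotent group $N$ on a bundle of frames. The principal difficulty is to prove that the orbits of $N$ close up. When all directions carry entropy an orbit has positive measure, and finiteness of $\mu$ produces periods; this is how the torus appears in \cite{KRH2}. For a singular measure an orbit may be a null set, and a priori it can accumulate on itself like a leaf of a solenoid. There is no ambient group, so Ratner's theorem \cite{R} is not available. Our main new result, Theorem \ref{closed}, says that the orbits are nevertheless compact. Its proof shows that every sufficiently good approximate period is close to an exact one.

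Several ideas are borrowed. Polynomial divergence of nearby orbits is the basic mechanism of Ratner's work. Passing to powers in order to detect a small displacement comes from the theory of groups without small subgroups \cite{MZ}. Closing lemmas for almost periodic orbits in homogeneous spaces appear in \cite{EMV}. In building $N$ we use commutators as in \cite{EK}, and we reorder Lyapunov flows by crossing Lyapunov hyperplanes, as is done for Anosov actions in \cite{SV}.

\section{Preliminaries}\label{prelim}

\subsection{Pesin sets and frames}
From now on $\alpha$ and $\mu$ are as in the Main Theorem, and $TM=E_1\oplus\dots\oplus E_m$ is the Lyapunov decomposition. We write $gx$ for $\alpha(g)x$ and $a^n$ for $\alpha(na)$. The stable manifold of $x$ for $a$ is $W_a(x)$, and $W^i(x)$ is the Lyapunov leaf tangent to $E_i$. We embed $M$ in a Euclidean space and extend the generators and their inverses to compactly supported smooth maps of that space. The letter $\theta$ denotes a constant in $(0,1)$ which depends only on $(\alpha,\mu)$. It will be decreased finitely many times.

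By a {\em Pesin set} we mean a set $K$ with the following property. For every $\eta>0$ there is $C_\eta$ such that for $x,y\in K$, $g\in\Zk$ and all $j$
\begin{gather}
C_\eta^{-1}e^{\chi_j(g)-\eta|g|}\le\|Dg|_{E_j(x)}\|\le C_\eta e^{\chi_j(g)+\eta|g|},\label{growth}\\
\angle(E_j(gx),E_j(gy))\le C_\eta e^{\eta|g|}|gx-gy|^\theta,\label{angles}
\end{gather}
and the angle between $E_j(gx)$ and the sum of the other $E_l(gx)$ is at least $C_\eta^{-1}e^{-\eta|g|}$. There are Pesin sets of measure arbitrarily close to one, see \cite{BP} and \cite[Sections 2 and 5]{KKRH}.

A {\em frame} over $x$ is $p=(x;e_1,\dots,e_m)$ with $0\ne e_j\in E_j(x)$. Frames form a bundle $\pi:P\to M$. The group $\D=(\R^*)^m$ acts on it on the right by scaling the vectors, and $\Zk$ acts on the left by derivatives. Both preserve the product of $\mu$ with Haar measure. For $\kappa\in\Z^m$ put $d^\kappa=\prod d_j^{\kappa_j}$ and $\kappa\chi=\sum\kappa_j\chi_j$.

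\begin{lemma}\label{vanish}
Let $f:P\to\R$ be measurable and $\Zk$-invariant, with $f(pd)=d^\kappa f(p)$. If $\kappa\chi\ne0$ then $f=0$ a.e.
\end{lemma}
\begin{proof}
Take $g$ with $\kappa\chi(g)<0$. If $f\neq0$ over $x$, then by \eqref{growth} the value of $|f|$ on unit frames over $g^nx$ tends to infinity. This contradicts Poincar\'e recurrence.
\end{proof}

\begin{lemma}\label{tempered}
Fix $i$ and $r$. Suppose that to a.e.\ frame $p$ there is assigned, measurably and $\Zk$-equivariantly, a $C^\infty$ curve $\gamma_p:\R\to M$ with $\gamma_p(0)=\pi p$ and $\gamma_{pd}(t)=\gamma_p(d_it)$. The assignment may also include $C^\infty$ vector fields $e_{p,j}(t)$ along $\gamma_p$, with $e_{p,j}(0)=e_j$ and $e_{pd,j}(t)=d_je_{p,j}(d_it)$. Let $\ell(x)$ be the least $\ell\ge2$ such that, for unit frames over $x$, all their derivatives of order $l$, $1\le l\le r+1$, are at most $\ell^l$ for $|t|\le1/\ell$. Then $\log\ell(gx)=o(|g|)$ for a.e.\ $x$. In particular $\gamma_p(\R)\subset W^i(x)$.
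\end{lemma}
\begin{proof}
By the chain rule $\ell(gx)\le C\ell(x)$ when $g$ is a generator or its inverse. So for each $g$ the function $\log\ell\circ g-\log\ell$ is bounded. Its Birkhoff averages converge, and by recurrence the limit is zero. Since $g\mapsto\log\ell(gx)$ is Lipschitz, convergence along all rays implies the first claim. Hence every $g$ with $\chi_i(g)<0$ contracts compact arcs of $\gamma_p$ exponentially.
\end{proof}

\subsection{Parallel transport and Lyapunov flows}
Suppose that the corresponding lines of two frames $p,p'$ are nearly parallel. Define $\Delta(p,p')\in\D$ by $\Delta_j=\pm|e_j'|/|e_j|$, with the sign of $\langle e_j,e_j'\rangle$. This ratio is multiplicative: $\Delta(p,p'')=\Delta(p,p')\Delta(p',p'')$. If the base points and the lines of $p$ and $p'$ are within $\omega$, then
\begin{equation}\label{ratio}
\Delta(gp,gp')=\Delta(p,p')\,(1+O(e^{C|g|}\omega)),
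\end{equation}
as long as the error term is small.

Let $a$ be regular, let $x$ and $y\in W_a(x)$ lie in a Pesin set, and let $p,p'$ be frames over them. By \eqref{angles} and \eqref{ratio} the sequence $\Delta(a^np,a^np')$ converges. We call $p'$ {\em parallel} to $p$ if the limit is $1$. This is an equivalence relation on frames over $W_a(x)$, invariant under $\Zk$ and $\D$. For $y\in W^i(x)$ it does not depend on the choice of $a$ with $\chi_i(a)<0$. Indeed, if also $\chi_i(g)<0$, then
$$\Delta(g^np,g^np')=1+O\Big(\sum_{l\ge0}e^{\eta(l+n)}|a^lg^nx-a^lg^ny|^\theta\Big)\to1.$$

The leaves $W^i$ carry invariant affine parameters \cite[Proposition 3.1]{KK}. In our notation these are parametrizations $\gamma^i_p:\R\to W^i(x)$ with $\gamma_p^i(0)=x$, whose velocity is the parallel translate of $e_i$. By \cite[Theorem 4.1 and Lemma 7.4]{KKRH}, applied to the suspension, there are two possibilities for each $i$. Either some set of full measure meets each leaf of $W^i$ in at most one point, or the conditional measures on $W^i$ are Lebesgue measures in the affine parameter. We let $S$ be the set of indices of the second kind, and $s=|S|$.

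For $i\in S$ let $\varphi^i_tp$ be the frame over $\gamma_p^i(t)$ parallel to $p$. This defines a flow on $P$. It preserves the measure, since the conditional measures on its orbits are $dt$. It commutes with $\Zk$, and $\varphi_t^i(pd)=(\varphi^i_{d_it}p)d$.

We need the recurrence property established in \cite{KKRH} in the following form.

\begin{proposition}\label{wall}
Let $i\in S$ and let $F$ be a $\Zk$-invariant measurable map from $P$ to a countably separated space. If $F(p)$ depends only on $x$ and $\pm e_i$, then $F$ is $\varphi^i$-invariant.
\end{proposition}
\begin{proof}
On the suspension $F$ becomes an $\R^k$-invariant function $F(z,\pm v)$ of $v\in E_i(z)$. Sections 5 and 6 of \cite{KKRH} provide a norm $\|\cdot\|_\e$ on $E_i$, continuous on Pesin sets, and a time change $\beta$ with an equivalent invariant measure, such that $\beta(\mathbf t)$ multiplies this norm by exactly $e^{\chi_i(\mathbf t)}$. Each $y\in W^i(z)$ is moved along its orbit to a point $\tilde y$ which is asymptotic to $z$ under $\beta(n\mathbf s)$, $\chi_i(\mathbf s)<0$. This correspondence respects the classes of conditional measures (proof of Lemma 7.1 there). Proposition 6.9 of \cite{KKRH} says that, for generic $\mathbf t\in\ker\chi_i$, every $\beta(\mathbf t)$-invariant function $f$ satisfies $f(\tilde y)=f(z)$ almost surely. This applies to $f(z)=F(z,v)$, where $\|v\|_\e=1$.

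Let $v'$ be the parallel translate of $v$ at $y$, and let $\tilde v$ be its image at $\tilde y$. The ratio of the norms of the images of $v$ and $\tilde v$ under $\beta(n\mathbf s)$ is constant, and it tends to one along returns to a Pesin set. So $\|\tilde v\|_\e=1$ and $F(y,v')=f(\tilde y)=f(z)=F(z,v)$. Finally, $\R^k$ carries every nonzero vector of $E_i$ to a unit one.
\end{proof}

\subsection{Entropy and dimension}
Brown, Rodriguez Hertz and Wang \cite[Theorem 13.1 and Corollary 13.2]{BRW} proved that for every $\alpha$-invariant measurable partition $\zeta$, including the trivial one, the conditional entropy satisfies
\begin{equation}\label{entropy}
h_\mu(g\mid\zeta)=\sum_{\chi_i(g)>0}h_\mu(g\mid\zeta\vee W^i).
\end{equation}
For trivial $\zeta$ the term with index $i$ equals $\chi_i(g)$ if $i\in S$ and zero otherwise. If $S$ is empty, all entropies vanish and the Main Theorem holds with trivial $N$. So we assume $s>0$.

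They also proved that the dimension of the conditional measures on stable manifolds is the sum of the dimensions along the corresponding Lyapunov foliations \cite[Corollary 13.4]{BRW}. By \cite{BPS} the pointwise dimension of a hyperbolic measure exists and is the sum of the stable and unstable dimensions. Hence
\begin{equation}\label{dimension}
\lim_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho}=s\qquad\text{for a.e.\ }x.
\end{equation}

\subsection{Normal forms}\label{normalforms}
Let $a$ be regular and let $V$ be the vector space with basis $\vv_j$, $\chi_j(a)<0$. We give the monomial vector field $x^\kappa\partial_j$ on $V$ the {\em weight} $\chi_j-\kappa\chi$. In each Weyl chamber we can choose $a\in\Zk$ on which no nonzero weight vanishes, and we do so. The fields whose weight is negative on $a$ span a finite-dimensional nilpotent Lie algebra $\uu=\bigoplus\uu_\beta$, graded by the weights. Let $U$ be the corresponding unipotent group of polynomial maps of $V$. It contains the translations. Let $Z$ be the group of invertible polynomial maps all of whose monomials have weight zero. It is the semidirect product of the diagonal group and the unipotent group $Z'$ of maps tangent to the identity. The group generated by translations and sub-resonance polynomials is $U\rtimes Z$.

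By the theorem of Kalinin and Sadovskaya on normal forms on stable manifolds \cite{KaSa}, there is a measurable family of $C^\infty$ diffeomorphisms $H_x:V\to W_a(x)$, tempered along $a$, with $H_x(0)=x$ and the following two properties. The maps $H_{gx}^{-1}gH_x$, $g\in\Zk$, belong to $U\rtimes Z$. So do the maps $H_x^{-1}H_y$, $y\in W_a(x)$.

We may assume that $H_{gx}^{-1}gH_x\in Z$. To see this write $H_{ax}^{-1}aH_x=w(x)z(x)$, with $z(x)\in Z$ and $w(x)$ in the stabilizer $U_0$ of the origin in $U$. Replacing $H_x$ by $H_xu(x)$, $u(x)\in U_0$, removes $w$ if
$$u(ax)=w(x)z(x)u(x)z(x)^{-1}.$$
Conjugation by the cocycle $z$ contracts $U$ exponentially, since its exponents on $\uu$ are the numbers $\beta(a)<0$. As $w$ is tempered, iteration from the past converges to a solution. A measurable solution is unique by Poincar\'e recurrence. Hence the family of sets $H_xu(x)Z$ is invariant under all of $\Zk$.

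We call the elements of $H_xZ$ {\em charts} at $x$. Let $\Ch$ be the set of pairs $(p,H)$, where $H$ is a chart at $\pi p$ and $DH(0)\vv_j=e_j$. It is a principal $\D\ltimes Z'$-bundle over $M$ on which $\Zk$ acts. We denote its points simply by $H$.

For a chart $H$ at $x$ and a typical $y\in W_a(x)$ there is a unique chart $H'$ at $y$ with $H^{-1}H'=u\in U$. Its vectors $DH'(0)\vv_j$ are parallel to those of $H$. Indeed, if $a^nH=H_{a^nx}z_n$, then $a^nH'=H_{a^nx}(z_nuz_n^{-1})z_n$, and $z_nuz_n^{-1}\to1$ exponentially. Thus the flows $\varphi^i$ with $i$ in
$$S_a=\{i\in S:\chi_i(a)<0\}$$
lift to nonsingular flows on $\Ch$, and $H^{-1}\circ\varphi^i_tH\in U$.

\section{Proof of Main Theorem}\label{mainproof}

In this section we derive the Main Theorem and the corollaries from Theorems \ref{group} and \ref{closed}, which are stated in the next section. The first gives a principal subbundle $P_0\subset P$ with group $\D_0$ on which the flows $\varphi^i$ generate an action of a nilpotent group $N$. Let $\D_0^+$ consist of the elements of $\D_0$ with positive entries, and put $L=N\rtimes\D_0$ and $L^+=N\rtimes\D_0^+$. The second theorem says that almost every stabilizer in $L^+$ is a lattice in $N$.

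\subsection{The fibers}
Let $\Lambda_p$ be the stabilizer of $p$ in $L$. The subgroup $\Lambda_p\cap L^+\subset N$ has finite index in it. So the image of $\Lambda_p$ in $\D_0$ is finite, and $\Lambda_p$ acts on $L/\D_0=N$ as a crystallographic group.

Fix a measurable section $x\mapsto p(x)$ of $P_0$. Writing a frame as $p(x)d$, we get a function $\log|d|$ on $P_0$ with values in the vector space $\log\D_0^+$, in which we choose coordinates. Almost every $N$-orbit carries an invariant probability measure. It depends measurably on the point, being a limit of F\o lner averages. Let $\tilde M$ be the union of the orbits on which each coordinate of $\log|d|$ has lower median zero. Multiplication by $d'\in\D_0$ shifts the medians by $\log|d'|$. Hence $\tilde M$ is an $N$-invariant finite cover of $M$, and $P_0=\tilde M\times\D_0^+$. The action of $N$ preserves the second coordinate, and therefore preserves the lift of $\mu$ to $\tilde M$. The ergodic components of this lift are the Haar measures on the orbits.

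Let $\Or$ be the partition of $M$ into projections of these orbits. It is $\alpha$-invariant because $\Zk$ commutes with $L$. Put $\psi_x(n)=\pi(p(x)n)$ and $\Lambda_x=\Lambda_{p(x)}$. Since $\psi_x(n)=\psi_x(n')$ exactly when $n'\in\Lambda_xn\D_0$, we obtain (1). If $gp(x)=p(gx)d$, then $g\psi_x(n)=\psi_{gx}(dnd^{-1})$, which is (2).

\subsection{The factor}
The conditional measure on almost every leaf $W^i$ is carried by one element of $\Or$. So the right side of \eqref{entropy} is the same for $\zeta=\Or$ as for trivial $\zeta$. By the Abramov--Rokhlin formula every element has zero entropy on $Y$. Conversely, a set in the Pinsker algebra of a regular element is saturated mod $0$ by stable and by unstable manifolds \cite[Theorem B]{LY}. Its lift is then invariant under all the flows $\varphi^i$, so the set is a union of elements of $\Or$. The entropy formula is \eqref{entropy}, and comparing it for $g$ and $-g$ gives $\sum_{i\in S}\chi_i=0$. This proves (3).

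\subsection{Stable manifolds}
The bi-Lipschitz property in (4) is Lemma \ref{distortion}(2), and smoothness along $N_a$ is a part of Theorem \ref{group}. Since $N_a$ preserves the measure, it remains to check that the conditional measure on $W_a(x)$ is carried by one orbit of $N_a$.

We have $N=N_{-a}N_a$. So almost all of $\Or(x)$ is covered by the $N_a$-orbits through regular points of $W_{-a}(x)$. A stable manifold contains at most countably many such points, because it meets $W_{-a}(x)$ transversally there. By (3) a stable conditional measure is carried by one element of $\Or$, and hence by countably many orbits of $N_a$. Take a partition $\xi$ subordinate to $W_a$ such that $a^n\xi$ increases to the partition into points. By the martingale theorem, the conditional measure of the orbit of $x$ in $(a^n\xi)(x)$ tends to one. Its distribution does not depend on $n$, so it equals one. \qed

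\subsection{Proofs of the corollaries}
If some element is a $K$-automorphism, then $Y$ is trivial by (3). If $\chi_j(a)<0$ for all $j\notin S$, we may take $a$ regular. Then by (3) the entropy of $a$ is the sum of all its positive exponents. By \cite{L} it has at most countably many ergodic components, each of which is Bernoulli up to a period. So $Y$ is atomic, and by ergodicity it is finite.

Suppose that $Y$ is finite and $g$ preserves the fibers. Then $gp=pl$ for some $l\in L$ which normalizes $\Lambda_p$, and $g$ acts on the fiber as the affine map $l$. Let $d$ be the diagonal part of $l$. The numbers $d_i$, $i\in S$, are the eigenvalues of an automorphism of $N$ which preserves a lattice, so they are algebraic units. Write $g^j(pn)=pn_jd^j$ with $n_j\in N$. By recurrence in $\Lambda_p\backslash N$, for a.e.\ $n$ the vectors of $pn_j$ are bounded above and below along a subsequence. Thus $\chi_i(g)=\log|d_i|$. This proves Corollary \ref{cor-finite}.

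In Corollary \ref{cor-dim} the set $S$ is nonempty and $\sum_{i\in S}\chi_i=0$, so $s\ge k+1$. At most $k$ exponents remain. They are linearly independent and hence simultaneously negative on some element. \qed

\section{The technical theorems}

\begin{theorem}\label{group}
There exist a closed subgroup $\D_0\subset\D$, a measurable principal $\D_0$-subbundle $P_0\subset P$ invariant under $\Zk$ and the flows $\varphi^i$, and a simply connected nilpotent Lie group $N$ with a basis $\{X_i\}_{i\in S}$ of its Lie algebra, such that the following holds.
\begin{enumerate}
\item The formula $pe^{tX_i}=\varphi^i_tp$ defines a measure preserving right action of $N$ on $P_0$. It is normalized by $\D_0$, with $de^{tX_i}d^{-1}=e^{d_itX_i}$.
\item For regular $a$ the vectors $X_i$, $i\in S_a$, span the Lie algebra of a subgroup $N_a$, and multiplication $N_a\times N_{-a}\to N$ is a diffeomorphism. For a.e.\ $p$ the map $n\mapsto\pi(pn)$ agrees a.e.\ on $N_a$ with a $C^\infty$ embedding into $W_a(\pi p)$.
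\item For $i\in S$ and a.e.\ $p$ the map $t\mapsto\varphi^i_tp$ agrees a.e.\ with a $C^\infty$ curve which starts at $p$.
\end{enumerate}
\end{theorem}

By Mackey's point realization theorem \cite[Appendix B]{Z} we may identify $P_0$, after discarding an invariant null set of $M$, with a conull subset of a Borel space on which $\Zk\times L$ acts everywhere. So stabilizers are defined.

\begin{theorem}\label{closed}
For a.e.\ $p\in P_0$ the stabilizer of $p$ in $L^+$ is contained in $N$ and is a lattice there.
\end{theorem}

\subsection{Outline of the proofs}
Theorem \ref{group} is proved in Section \ref{nilgroup}. Proposition \ref{wall} forces equivariant functions to be polynomials along the flows. It follows that in a chart each flow is a one-parameter subgroup of $U$. This gives a group $N_a$ for each Weyl chamber, and these groups fit together.

Theorem \ref{closed} occupies Sections \ref{estimates}--\ref{conclusion}. By \eqref{dimension} the dimension of $\mu$ equals that of one orbit. Hence an orbit returns within distance $\delta$ of itself after an excursion of length $\delta^{-o(1)}$. Such a return gives an approximate period $\la\in L$ of the map $n\mapsto\pi(pn)$. In Section \ref{divergence} we show that the displacement produced by $\la$, written in the parallel frame, is a polynomial on $N$ up to an error of higher order. We also show that displacements add when $\la$ is iterated. On the other hand, for lack of room some power $\la^J$ lies near a much better approximate period. The $J$-th root of that period is then close to $\la$ and is also much better. Repeating this step we converge to an exact period.

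\section{The nilpotent group}\label{nilgroup}

\subsection{Equivariant functions are polynomials}

\begin{lemma}\label{polynomial}
Let $i\in S$ and $r\ge0$, and let $\Pi$ be the space of polynomials of degree less than $r$. Suppose that $u_p$, $p\in P$, is a measurable family of measurable functions on $\R$, defined modulo $\Pi$, and that modulo $\Pi$
$$u_{gp}=u_p,\qquad u_{pd}(t)=d^\kappa u_p(d_it),\qquad u_{\varphi^i_{t'}p}(t)=u_p(t'+t).$$
Then for a.e.\ $p$ the function $u_p$ agrees a.e.\ with a polynomial of degree at most $r$.
\end{lemma}
\begin{proof}
The finite-dimensional space $\Pi+\R u_p$ depends only on $x$ and $e_i$. Apply Proposition \ref{wall} to the unordered pair of spaces which correspond to $\pm e_i$. It shows that almost every translate of $\Pi+\R u_p$ is one of these two spaces. So the group of translations which preserve $\Pi+\R u_p$ has positive measure and equals $\R$. A finite-dimensional translation invariant space of measurable functions consists of exponential polynomials. Thus $u_p$ is, modulo $\Pi$, a multiple of $t^r$ or of $e^{\omega(p)t}$ with $\omega(p)\ne0$. Put $\omega(p)=0$ in the first case. Then $\omega$ is $\Zk$-invariant and $\omega(pd)=d_i\omega(p)$, so $\omega=0$ by Lemma \ref{vanish}.
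\end{proof}

Fix $a$ as in Section \ref{normalforms}. Order the monomial basis of $\uu$ by decreasing $\beta(a)$, and within one weight by increasing degree. Brackets with $\uu$ and with the Lie algebra of $Z'$ send each basis vector into the span of the later ones. Consider the corresponding exponential coordinates on $U$. A coordinate of $uu'$ is the sum of that coordinate of $u$ and of $u'$ and a polynomial in their earlier coordinates. Conjugation by $Z'$ adds to a coordinate a combination of earlier coordinates of the same weight.

\begin{lemma}\label{tensors}
Let $f:\Ch\to\uu$ be measurable and $\Zk$-invariant, and let $f(Hz)=d^\kappa\operatorname{Ad}(z)^{-1}f(H)$ for $z\in\D\ltimes Z'$ with diagonal part $d$. Then $f$ takes values in $\uu_{\kappa\chi}$ and is invariant under $\varphi^i$ for $i\in S_a$.
\end{lemma}
\begin{proof}
Among the coordinates of $f$ of a given weight $\beta$, take the first one which does not vanish a.e. It descends to a homogeneous function on $P$, and Lemma \ref{vanish} gives $\kappa\chi-\beta=0$. This is the first claim.

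Next apply Lemma \ref{polynomial} to the coordinates of $t\mapsto f(\varphi_t^iH)$, one after another. At each step the earlier coordinates are polynomials of bounded degree, so modulo such polynomials the next one depends only on $p$. We get $f(\varphi^i_tH)=\sum_lt^lf_l(H)$ for a.e.\ $t$. The map $f_l$ satisfies the assumptions of the lemma with $d^\kappa d_i^l$ in place of $d^\kappa$. Its values therefore have weight $\kappa\chi+l\chi_i$. They also have weight $\kappa\chi$. So $f_l=0$ for $l\ge1$, and $f$ is invariant.
\end{proof}

\begin{proposition}\label{oneparameter}
For $i\in S_a$ there is a map $\xi_i:\Ch\to\uu_{\chi_i}$, invariant under all $\varphi^j$, $j\in S_a$, such that $\varphi^i_tH=H\exp(t\xi_i(H))$ almost everywhere. The value of the vector field $\xi_i(H)$ at the origin is $\vv_i$.
\end{proposition}
\begin{proof}
The map $F(H,t)=H^{-1}\circ\varphi^i_tH\in U$ is $\Zk$-invariant, and
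$$F(Hz,t)=z^{-1}F(H,d_it)z,\qquad F(H,t'+t)=F(H,t')F(\varphi^i_{t'}H,t).$$
So Lemma \ref{polynomial} again applies to its coordinates one after another. After a change on a null set, $F$ is polynomial in $t$. By Lemma \ref{tensors} the map $\log F(H,0)$ has values of weight zero, and hence vanishes. The same lemma applies to $\xi_i(H)=\partial_tF(H,0)$ and shows that it is invariant and has weight $\chi_i$. Differentiating the cocycle identity at $t=0$ now gives $F(H,t)=\exp(t\xi_i(H))$. The last claim holds because $H(F(H,t)0)=\gamma^i_p(t)$.
\end{proof}

Since no two exponents are proportional, any two are negative in a common Weyl chamber. So the proposition shows that every vector of $\varphi^i_tp$ is smooth in $t$. This is part (3) of Theorem \ref{group}.

\subsection{Commutators}

\begin{lemma}\label{brackets}
Let $i,j\in S_a$. If $\chi_i+\chi_j=\chi_l$ with $l\in S$, then $[\xi_i,\xi_j]=c_{ij}\xi_l$ for a function $c_{ij}$. Otherwise $[\xi_i,\xi_j]=0$, and we put $c_{ij}=0$.
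\end{lemma}
\begin{proof}
Let $\zeta=[\xi_i,\xi_j]$. The free nilpotent Lie group on two generators is generated by their one-parameter subgroups. Hence $\exp\zeta$ is a word in elements $\exp(t\xi_i)$ and $\exp(t\xi_j)$, with times which do not depend on $H$. So $H\mapsto H\exp\zeta(H)$ is a nonsingular transformation of $\Ch$. We use the fact that two charts at the same point which differ by an element of $U$ coincide. In particular, if $\zeta$ vanishes at the origin then $\zeta=0$. This settles the case when $\chi_i+\chi_j$ is not an exponent.

Let $\chi_i+\chi_j=\chi_l$. A field of weight $\chi_l$ is constant on the axis $\R\vv_l$, since no other exponent is a multiple of $\chi_l$. So $\zeta=c\vv_l$ on the axis. For the same reason $Z$ preserves the axis and acts on it linearly. By Lemma \ref{tempered}, $H(\R\vv_l)\subset W^l(x)$. Thus our transformation moves $x$ to the point $H(c\vv_l)$ of $W^l(x)$. If $l\notin S$, this forces $c=0$ a.e., and $\zeta=0$. If $l\in S$, then for a.e.\ $t$ both $H\exp(\zeta)\exp(t\xi_l)$ and $H\exp((c+t)\xi_l)$ are charts at $H((c+t)\vv_l)$. So $\zeta=c\xi_l$.
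\end{proof}

The fields $\xi_i(H)$, $i\in S_a$, therefore span the Lie algebra of a subgroup of $U$. They are independent at the origin and the subgroup is unipotent. So $u\mapsto H(u0)$ embeds it into $W_a(x)$. The derivative of this map along the left invariant field $\xi_j$ is the vector $e_j$ of the chart $Hu$. Writing $\partial_i$ for the derivative along $\varphi^i$, we obtain
\begin{equation}\label{cij}
c_{ij}e_l=\partial_ie_j-\partial_je_i.
\end{equation}
Hence $c_{ij}$ is a function on $P$ which does not depend on $a$. It is defined for all $i,j\in S$. It is $\Zk$-invariant, and $c_{ij}(pd)=d_id_jd_l^{-1}c_{ij}(p)$. By Lemma \ref{polynomial} with $r=0$ it is invariant under all the flows.

The space of orbits of a linear action of $\D$ by characters $d^\kappa$ is countably separated. By ergodicity the vector $(c_{ij}(p))$ lies a.e.\ in the orbit of one vector $(c^0_{ij})$. Put
$$P_0=\{p:c_{ij}(p)=c_{ij}^0\text{ for all }i,j\},\qquad\D_0=\{d:d_l=d_id_j\text{ whenever }c^0_{ij}\ne0\}.$$
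The group $\D_0$ is the product of $\D_0^+$ and a group of signs. It contains the element $e^{\chi(\mathbf t)}=(e^{\chi_j(\mathbf t)})_j$ for every $\mathbf t\in\R^k$. Let $N_a$ be the simply connected nilpotent group with structure constants $c^0_{ij}$, $i,j\in S_a$. A word in the flows which is trivial in $N_a$ fixes the charts over $P_0$. It then fixes base points, and by transitivity of parallel transport it fixes frames. Thus the flows $\varphi^i$, $i\in S_a$, generate a faithful action of $N_a$ on $P_0$.

\subsection{Crossing the Lyapunov hyperplanes}
Let $N$ be the group of transformations of $P_0$, mod $0$, generated by all the flows. It contains the groups $N_a$ and is normalized by $\D_0$.

First, $N_a\cap N_{-a}$ is trivial. Take $n$ in it and let $n_t$ be its conjugate by $e^{\chi(ta)}$. For a.e.\ $p$ the curve $t\mapsto\pi(pn_t)$ agrees a.e.\ with a smooth curve in $W_a(x)$, and also with a smooth curve in $W_{-a}(x)$. Almost all its points are regular, so its velocity is both stable and unstable. Hence the curve is constant. It tends to $x$ as $t\to\infty$, and so $n=1$.

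Let $a$ and $a'$ lie in adjacent Weyl chambers. Exactly one exponent $\chi_i$ changes sign, say $\chi_i(a)<0<\chi_i(a')$. If $i\notin S$, the groups for $a$ and $a'$ are the same. If $i\in S$, then
$$N_a=N_{a'}\,e^{\R X_i},\qquad N_{-a'}=e^{\R X_i}N_{-a},$$
and both decompositions are analytic diffeomorphisms. So the set $N_aN_{-a}$ does not depend on $a$. It is then invariant under left multiplication by every $N_a$, and equals $N$.

The bijections $N_a\times N_{-a}\to N$ define one and the same analytic structure on $N$. Left multiplication $N_a\times N\to N$ is analytic for each $a$. Hence multiplication in $N$ is analytic, and $N$ is a simply connected Lie group with basis $\{X_i\}$. Conjugation by $e^{\chi(ta)}$ gives the invertible derivation $X_i\mapsto\chi_i(a)X_i$. By Jacobson's theorem \cite{J} the group $N$ is nilpotent. This proves Theorem \ref{group}. \qed

\section{Estimates along the orbits}\label{estimates}

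\subsection{Boxes and good sets}
The terms of the lower central series are $\D_0$-invariant, so they are spanned by basis vectors. We number $S=\{1,\dots,s\}$ compatibly with this series and use the coordinates $n=e^{n_1X_1}\cdots e^{n_sX_s}$, with $|n|=\max|n_i|$. Haar measure is Lebesgue measure, and
\begin{equation}\label{product}
(nn')_l=n_l+n'_l+(\text{a polynomial in }n_i,n'_i,\ i<l).
\end{equation}
For $\la=hn\in L$, $h\in\D_0$, put $\|\la\|=\max\{|n|,|h_j|^{\pm1}\}$. Distances in $L$ are measured in the coordinates $(h,n)$.

For each $i\in S$ fix $a_i$ with $\chi_i(a_i)<0$. Choose $b>0$ and $C_1$ so that $\chi_i(a_i)\le-2b$ and the $C^2$ norms of $a_i^{\pm n}$ are at most $e^{C_1n}$. Then fix
$$r\ \text{ with }\ (r+1)b\ge70\,C_1,\qquad\e=10^{-3}s^{-1}(r+1)^{-s}.$$

A {\em box} is a set $B=\{n:|n_i|\le T_i\}$. It is {\em $T$-admissible} if $T_1\ge T^{m_0}$ and $T_{i+1}\ge T_i^{m_0}$, where $m_0$ is a large constant which depends on $N$. The smallest such box is $B(T)$. We always take $T$ larger than a suitable constant. Then by \eqref{product} a left translation by $n$ with $|n|\le T$ changes $B$ by a proportion at most $\e$. A box is {\em admissible for $\la$} if it is $T$-admissible with $T\ge\|\la\|$.

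Let $K_0$ be a Pesin set on which all the statements made so far for a.e.\ point hold. We require that on $K_0$ the convergence is uniform in \eqref{dimension}, and in Lemma \ref{tempered} for the curves of Theorem \ref{group}(3). We also require that some section of $P_0$ is {\em bounded} over $K_0$, meaning that the lengths of its vectors are bounded above and below.

For a frame $q$ over $K_0$ and $i\in S$, denote by $(\gamma_q(t),e_q(t))$ the smooth curve of Theorem \ref{group}(3). It equals $\varphi^i_tq$, and for $q\in P_0$ also $qe^{tX_i}$, at every $t$ for which that frame lies over $K_0$. Indeed, the smooth curves through the two frames agree a.e.\ after a shift, hence everywhere. We regard $e_q(t)$ as a linear map from $\R^m$ onto the tangent space, and write $e^+$ for the left inverse of such a map $e$ which vanishes on the normal space.

Let $q$ be a unit frame over $K_0$ and $a=a_i$. Put $\gamma_n(t)=a^n\gamma_q(t)$ and $\hat e_n(t)=Da^ne_q(t)d_n^{-1}$, where $d_n\in\D$ makes $\hat e_n(0)$ a unit frame. This is the curve through a unit frame over $a^nx$, with time slowed down by a factor $O(e^{-3bn/2})$. By Lemma \ref{tempered}, for $T\ge2$, $n\ge C\log T$, $|t|\le T$ and $0\le l\le r+1$,
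\begin{equation}\label{derivatives}
|\gamma_n^{(l)}(t)|+|\hat e_n^{(l)}(t)|+|(\hat e_n^+)^{(l)}(t)|\le C_\eta e^{(\eta-lb)n}.
\end{equation}
Taking $n$ of order $\log T$ and applying $a^{-n}$, we see that $e_q(t)$, $e_q(t)^+$ and $\gamma_q'(t)$ are bounded by $T^C$ for $|t|\le T$.

For a set $K$ let $K'$ consist of those $x\in K$ for which the following holds: for each $i\in S$ and each interval centered at $0$, the point $\gamma^i_q(t)$, $\pi q=x$, lies in $K$ for all $t$ in the interval outside a proportion $\e/s$. Then $\mu(M\setminus K')\le C\mu(M\setminus K)$. This is the Hardy--Littlewood inequality, applied on the elements of partitions subordinate to $W^i$ which increase to whole leaves. Let $K_{j+1}$ be obtained from $K_j$ by applying this operation $s$ times. Thus for a frame $q\in P_0$ over $K_{j+1}$ and any box $B$,
\begin{equation}\label{goodbox}
\text{all the frames }qe^{n_1X_1}\cdots e^{n_lX_l},\ l\le s,\text{ lie over }K_j
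\end{equation}
for a proportion at least $1-\e$ of $n\in B$.

The measure of $K_4$ can be made arbitrarily close to one. So it is enough to prove Theorem \ref{closed} for a bounded frame $p\in P_0$ over $K_4$, which we now fix. For $l,\la\in L$ write
$$pl=(\psi(l),e(l)),\qquad\Omega_j(\la)=\{n\in N:\psi(n),\psi(\la n)\in K_j\}.$$
Note that $\psi(l)$ depends only on $l\D_0$.

\begin{lemma}\label{connect}
\begin{enumerate}
\item If $B$ is admissible for $\la$, then $\Omega_3(\la)$ fills a proportion at least $1-3\e$ of $B$.
\item Let $q,q'\in P_0$ and $v\in N$, and suppose that $q,q',qv,q'v$ lie over $K_{j+1}$. Then $v$ is a product of $2s$ elements $e^{tX_i}$ with $|t|\le(2+|v|)^C$, such that all the partial products carry both $q$ and $q'$ to frames over $K_j$. If $|v|$ is small, one can take $|t|\le C|v|$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\la=hu$, then $\psi(\la n)=\psi(hunh^{-1})$. The set $uB$ differs from $B$ by a proportion $\e$, and $hBh^{-1}$ is a box. Now use \eqref{goodbox}.

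(2) Take $B$ admissible for $v$. The endpoints of the paths \eqref{goodbox} which are good for both $q$ and $q'$ fill $1-2\e$ of $B$. Those of the paths which are good for $qv$ and $q'v$ fill $1-2\e$ of $vB$. So the two sets meet. For small $v$ use a cube with side $C|v|$ instead.
\end{proof}

\subsection{Distortion and returns}

\begin{lemma}\label{distortion}
Let $q\in P_0$ be a bounded frame and $v\in N$, with $q$ and $qv$ over $K_1$.
\begin{enumerate}
\item For every $\eta>0$ the lengths of the vectors of $qv$ and their inverses are at most $C_\eta(2+|v|)^\eta$.
\item If $|v|$ is small, then $C^{-1}|v|\le|\pi(qv)-\pi q|\le C|v|$ and $|qv-q|\le C|v|$.
\end{enumerate}
\end{lemma}
Here and below $|q-q'|$ is the Euclidean distance between frames.
\begin{proof}
(1) By Lemma \ref{connect}(2) it suffices to treat $v=e^{tX_i}$ with both ends over $K_0$. For $n$ of order $\log(2+|t|)$ the frames $a_i^nq$ and $a_i^nqv$ have comparable lengths, by \eqref{derivatives}. Now apply \eqref{growth} at both points.

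(2) Let $v=\prod e^{t_lX_{i_l}}$ with $|t_l|\le C|v|$, as in Lemma \ref{connect}(2). Each factor changes the frame by $O(|v|)$. Hence $\pi(qv)-\pi q=\sum t_le_{i_l}+O(|v|^2)$, while $\log v=\sum t_lX_{i_l}+O(|v|^2)$.
\end{proof}

The next lemma is the only place where the dimension of $\mu$ is used.

\begin{lemma}\label{pigeon}
Let $\eta>0$ and let $\tau\le\rho$ be small enough. Suppose that $q_1,\dots,q_J\in P_0$ are bounded frames over $K_3$, that their base points lie in a ball of radius $\rho$, and that $J\ge\tau^{-\eta}$. Then there are $j\ne j'$ and $v,v'\in N$ with $|v|,|v'|\le\rho$, such that the base points of $q_jv$ and $q_{j'}v'$ lie in $K_2$ and are within $\tau$ of each other.
\end{lemma}
\begin{proof}
By \eqref{goodbox} and Lemma \ref{distortion}(2), for each $j$ there are at least $C^{-1}(\rho/\tau)^s$ points $\pi(q_jv)\in K_2$, $|v|\le\rho$, which are $\tau$-separated. If the conclusion fails, the balls of radius $\tau/2$ around all these points are disjoint. They lie in a ball of radius $C\rho$. By \eqref{dimension},
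$$J\,C^{-1}(\rho/\tau)^s(\tau/2)^{s+\eta/3}\le(C\rho)^{s-\eta/3}.$$
So $J\le C\tau^{-2\eta/3}$, a contradiction.
\end{proof}

\subsection{H\"older estimates}
In the rest of the proof $R$ is a large parameter. A number, an element of $L$, or a box is {\em moderate} if its size is at most $R^C$. A frame is moderate if the lengths of its vectors and their inverses are. We write $A\prec A'$ for $|A|\le R^CA'$. For a polynomial this refers to the coefficients. The exponents $C$ never depend on $R$, and a conclusion ``for all moderate $n$'' holds for any prescribed exponent. Only finitely many exponents will occur. The small numbers $\delta,\sigma,\omega$ are always assumed to be at most $R^{-C_0}$, where $C_0$ is large compared to all of them. The constant $\theta$ does not depend on these exponents.

\begin{lemma}\label{holder}
Let $i\in S$, let $q,q'\in P$ be moderate frames over $K_0$, and let $t$ be moderate.
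\begin{enumerate}
\item If $|q-q'|\le\delta$, then $|\gamma_q(t)-\gamma_{q'}(t)|\le\delta^\theta$.
\item Suppose that $|\pi q-\pi q'|\le\delta$, and that $\gamma_q(t)$ and $\gamma_{q'}(t)$ lie in $K_0$ and are within $\delta$. Then $\Delta(\varphi^i_tq,\varphi^i_tq')=\Delta(q,q')(1+O(\delta^\theta))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The curves have moderate speed, so we may assume that $q$ and $q'$ are unit frames. Let $w_l$ be the difference of the $l$-th derivatives of $\gamma_q$ and $\gamma_{q'}$ at $0$. We show by induction that for $l\le r$ it is bounded by a positive power of $\delta$. This is clear for $l=0,1$. Let $l\ge2$ and $\omega=\max_{l'<l}|w_{l'}|$. Both curves lie in $M$, so the normal component of $w_l$ is $O(\omega)$. For any $g$ the difference of the $l$-th derivatives of $g\gamma_q$ and $g\gamma_{q'}$ is $Dg\,w_l+O(e^{C|g|}\omega)$. By Lemma \ref{tempered} each of these derivatives is $O(e^{l\chi_i(g)+\eta|g|})$. Hence the $E_j$-component of $w_l$ is
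$$O\big(e^{(l\chi_i-\chi_j)(g)+3\eta|g|}+e^{C|g|}\omega\big).$$
Since $l\chi_i\ne\chi_j$, we can take $g$ on a ray where $l\chi_i-\chi_j$ is negative, with $|g|$ a small multiple of $|\log\delta|$. This completes the induction.

By Taylor's formula and \eqref{derivatives},
$$a_i^n\gamma_q(t)-a_i^n\gamma_{q'}(t)\prec e^{Cn}\max_{l\le r}|w_l|+e^{-60C_1n}.$$
Applying $a_i^{-n}$ costs a factor $e^{C_1n}$. It remains to take for $n$ a small multiple of $|\log\delta|$.

(2) Take $n$ in the same way. By \eqref{angles} and \eqref{ratio}, applying $a_i^n$ changes each of the two ratios by a factor $1+O(\delta^\theta)$, with a smaller $\theta$. By \eqref{derivatives}, $\Delta(a_i^nq,a_i^n\varphi^i_tq)-1\prec e^{-bn/2}$, and the same holds for $q'$. Now use multiplicativity of $\Delta$.
\end{proof}

Applying this lemma and \eqref{angles} along the paths of Lemma \ref{connect}(2), we obtain the following.

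\begin{corollary}\label{propagate}
Let $\la\in L$ be moderate.
\begin{enumerate}
\item If $|p\la n-pn|\le\delta$ for one moderate $n\in\Omega_2(\la)$, then $|p\la n-pn|\le\delta^\theta$ for all moderate $n\in\Omega_2(\la)$.
\item If $|\psi(\la n)-\psi(n)|\le\delta$ for all moderate $n\in\Omega_2(\la)$, then the values of $\Delta(pn,p\la n)$ at moderate $n\in\Omega_3(\la)$ agree up to a factor $1+O(\delta^\theta)$.
\end{enumerate}
\end{corollary}

\begin{lemma}\label{match}
Let $q,q'\in P_0$ be moderate frames over $K_1$ with $|\pi q-\pi q'|\le\delta$. Then there is $d\in\D_0$ with $|\Delta(q,q')d-1|\le\delta^\theta$ and $|q-q'd|\le\delta^\theta$.
\end{lemma}
\begin{proof}
Let $\Delta=\Delta(q,q')$ and $q''=q'\Delta^{-1}\in P$. By \eqref{angles} and Lemma \ref{holder}, the frames $\varphi^i_tq$ and $\varphi_t^iq''$ are within some power $\delta^{\theta_1}$ whenever $|t|\le1$ and both lie over $K_0$. By the definition of $K_1$ there is such a $t$ of order $\delta^{\theta_1/2}$. The second derivatives of the two curves are moderate, so their first derivatives at $0$ differ by $\prec\delta^{\theta_1/2}$. By \eqref{cij} the same is true of $c_{ij}(q)=c^0_{ij}$ and $c_{ij}(q'')=c^0_{ij}\Delta_l/(\Delta_i\Delta_j)$. Thus the signs of $\Delta$ satisfy the equations of $\D_0$ exactly. The logarithms $\log|\Delta_j|$ satisfy the corresponding linear equations up to a power of $\delta$, and we replace them by the nearest solution.
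\end{proof}

\section{Polynomial divergence}\label{divergence}

\subsection{Displacement along one leaf}

\begin{lemma}\label{line}
Let $i\in S$, let $q,q'$ be moderate frames over $K_0$, and let $w(t)=\gamma_{q'}(t)-\gamma_q(t)$. Suppose that $w(t)\prec\sigma$ at $r+1$ moderate values of $t$ which are $1$-separated. Then there is a polynomial $Q:\R\to\R^m$ of degree at most $r$, with $Q\prec\sigma$, such that $|w(t)-e_q(t)Q(t)|\le\sigma^{7/4}$ for all moderate $t$.
\end{lemma}
\begin{proof}
Let $a=a_i$ and choose $n$ with $e^{C_1n}$ of order $\sigma^{-1/20}$. Put $w_n=a^n\gamma_{q'}-a^n\gamma_q$. For moderate frames \eqref{derivatives} holds up to a moderate factor. So by the choice of $r$ both $w_n$ and $\hat e_n^+w_n$ differ from their Taylor polynomials of degree $r$ by at most $\sigma^3$, for moderate $t$. At the given $r+1$ points $w_n\prec\sigma^{19/20}$. By interpolation this holds for all moderate $t$.

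The map $\hat e_n\hat e_n^+$ is the orthogonal projection to the tangent space of $M$. Hence $w_n=\hat e_n\hat e_n^+w_n+O(|w_n|^2)$. Applying $a^{-n}$ we get
$$w(t)-e_q(t)\,d_n^{-1}\hat e_n^+(t)w_n(t)=O(e^{C_1n}|w_n(t)|^2)\prec\sigma^{37/20}.$$
Let $Q$ be the Taylor polynomial of $d_n^{-1}\hat e_n^+w_n$. It satisfies the required estimate. It is $\prec\sigma$ at the given points, so $Q\prec\sigma$.
\end{proof}

\subsection{Displacement along an orbit}
Give the coordinates $n_1,\dots,n_s$ rapidly increasing degrees, so that in \eqref{product} the polynomial has smaller degree than $n_l$. Let $\Po$ be the space of polynomial maps $N\to\R^m$ of degree at most a large constant, which depends only on $N$ and $r$. It is invariant under left translations and diagonal automorphisms. We will use the Remez inequality in the following form: if an element of $\Po$ is bounded by $A$ on half of a box with sides at least one, then its coefficients are $O(A)$.

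\begin{proposition}\label{orbitpoly}
Let $\la\in L$ be moderate and let $B$ be a moderate box admissible for $\la$. Suppose that $\psi(\la n)-\psi(n)\prec\sigma$ on a proportion at least $1-6\e$ of $B$. Then there is $Q\in\Po$, $Q\prec\sigma$, such that
$$|\psi(\la n)-\psi(n)-e(n)Q(n)|\le\sigma^{3/2}\quad\text{for all moderate }n\in\Omega_2(\la).$$
\end{proposition}
\begin{proof}
Let $B'\supset B$ be a moderate box which is admissible for $\la$ and for all $n$ in the prescribed range. We first construct $Q$ on most of $B'$ by interpolation.

For each $i$ choose nodes $t_{i,0},\dots,t_{i,r}$ in the $i$-th side of $B$. With $n\in B'$ we associate a tree of depth $s$ with root $n$. The children of a vertex $v$ of level $i-1$ are the points $ve^{(t_{i,j}-v_i)X_i}$, $0\le j\le r$. The first $i$ coordinates of a vertex of level $i$ are nodes. In particular the leaves form a grid in $B$ which does not depend on $n$.

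Let $n$ and the nodes be independent and uniformly distributed. By \eqref{product}, the distribution of a vertex of level $i$ is within $\e$ of the uniform distribution on the box which has the first $i$ sides of $B$ and the remaining sides of $B'$. That box is admissible for $\la$. So each vertex lies in $\Omega_3(\la)$ with probability at least $1-4\e$, and each leaf lies in the given subset of $B$ with probability at least $1-7\e$. There are at most $2s(r+1)^s$ vertices. By the choice of $\e$ we can fix $1$-separated nodes such that all these conditions hold for three quarters of the points $n\in B'$.

For such $n$ we apply Lemma \ref{line} to the frames $pv$ and $p\la v$, moving from the leaves to the root. These frames are moderate by Lemma \ref{distortion}(1). Put $\Xi(v)=e(v)^+(\psi(\la v)-\psi(v))$. At each vertex $v$ of level $i-1$ we find that $\psi(\la v)-\psi(v)\prec\sigma$ and that
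$$\Xi(v)-\sum_j\mathcal L_{i,j}(v_i)\,\Xi\big(ve^{(t_{i,j}-v_i)X_i}\big)\prec\sigma^{7/4},$$
where $\mathcal L_{i,j}$ are the Lagrange polynomials of the nodes. The coordinates of the vertices are polynomials in $n$ of bounded degree with moderate coefficients. Substituting, we obtain $Q\in\Po$, $Q\prec\sigma$, such that
\begin{equation}\label{fitted}
\psi(\la n)-\psi(n)-e(n)Q(n)\prec\sigma^{7/4}
\end{equation}
on three quarters of $B'$.

Now let $n\in\Omega_2(\la)$ be in the prescribed range. For at least half of the $u\in B'$, all the points $ne^{u_1X_1}\cdots e^{u_lX_l}$ lie in $\Omega_1(\la)$ and the last one satisfies \eqref{fitted}. Suppose that $v\in\Omega_1(\la)$ is moderate, and that $ve^{tX_i}$ lies in $\Omega_1(\la)$ and satisfies \eqref{fitted} for a fixed positive proportion of $t$ in the $i$-th side of $B'$. Then Lemma \ref{line} applies at $v$, and by interpolation its polynomial differs from $Q(ve^{tX_i})$ by $\prec\sigma^{7/4}$. So $v$ satisfies \eqref{fitted}, with a larger implied exponent. By Fubini's theorem we can use this for $i=s,s-1,\dots,1$, halving the proportion each time. We conclude that $n$ satisfies \eqref{fitted}.
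\end{proof}

\subsection{Powers of an approximate period}
Extend $Q\in\Po$ to $L$ by $Q(nh)=h^{-1}Q(n)$. Then $e(l)Q(l)$ depends only on $l\D_0$. For $\la\in L^+$ define an operator on $\Po$ by $(\Tr Q)(n)=Q(\la n)$. In the monomial basis $\Tr$ is triangular with {\em positive} diagonal entries.

\begin{proposition}\label{powers}
Let $\la\in L^+$, $\|\la\|\le2R$, and $\sigma\le\omega$. Suppose that
$$\psi(\la n)-\psi(n)\prec\sigma\quad\text{and}\quad e(\la n)-e(n)\prec\omega$$
for all moderate $n\in\Omega_2(\la)$. Then the following holds uniformly for $1\le j\le R$.
\begin{enumerate}
\item The element $\la^j$ is moderate, and $\Delta(pn,p\la^jn)=1+O(j\omega^\theta)$ for moderate $n\in\Omega_3(\la^j)$.
\item There is $Q_j\in\Po$, $Q_j\prec\sigma$, such that $|\psi(\la^jn)-\psi(n)-e(n)Q_j(n)|\le\sigma\omega^{1/3}$ for moderate $n\in\Omega_2(\la^j)$.
\item $Q_j=(1+\Tr+\dots+\Tr^{j-1})Q_1+O(\sigma\omega^{1/4})$.
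\end{enumerate}
\end{proposition}
\begin{proof}
Let $h$ be the diagonal part of $\la$ and put $\sigma_1=\sigma\omega^{-1/10}$, so that $\sigma_1^{3/2}\le\sigma\omega^{0.35}$. To keep the implied exponents from growing with $j$, we prove by induction the following statement with fixed thresholds: $\|h^j\|\le2R$; the estimate for $\Delta$ in (1) holds; the coefficients of $Q_j$ are at most $\sigma_1$; the error in (2) is at most $\sigma_1^{3/2}$; and, with $Q_0=0$,
\begin{equation}\label{recursion}
Q_j=\Tr Q_{j-1}+Q_1+O(\sigma\omega^{1/3}).
\end{equation}
For $j=1$ this follows from the assumptions and Proposition \ref{orbitpoly}.

Assume it up to $j$. Then $\|h^i\|\le4R^2$ for $i\le j+1$. A coordinate of a product of $j+1$ elements of $N$ is a sum of at most $Cj^C$ monomials of bounded degree in the coordinates of the factors. So $\la^i$ and $\Tr^i$ are moderate for $i\le j+1$, with a fixed exponent. Let $B$ be a moderate box admissible for all these $\la^i$. For $n$ in $B\cap\Omega_3(\la)\cap\Omega_3(\la^{j+1})$, which fills $1-6\e$ of $B$, we have
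\begin{align*}
\psi(\la^{j+1}n)-\psi(n)&=e(\la n)Q_j(\la n)+e(n)Q_1(n)+O(\sigma_1^{3/2})\\
&=e(n)(\Tr Q_j+Q_1)(n)+O(\sigma\omega^{0.35}).
\end{align*}
The right side is $\prec\sigma_1$. So Proposition \ref{orbitpoly} gives $Q_{j+1}$ with error $\sigma_1^{3/2}$, and the Remez inequality gives \eqref{recursion} for $j+1$. Summing \eqref{recursion} we get (3) for $j+1$. Hence $Q_{j+1}\prec\sigma$, and its coefficients are at most $\sigma_1$.

At the same points $n$ we have
$$\Delta(pn,p\la^{j+1}n)=\Delta(pn,p\la n)\,\Delta(p\la n,p\la^j\la n).$$
Corollary \ref{propagate}(2) transfers the resulting estimate to the other moderate points of $\Omega_3(\la^{j+1})$. So the error in (1) grows by $O(\omega^\theta)$ in one step.

Finally, $p\la^{j+1}n=pvh^{j+1}$ with moderate $v\in N$. By Lemma \ref{distortion}(1) the vectors of $pv$ and $pn$ have lengths between $R^{-1/4}$ and $R^{1/4}$. Since $\Delta$ is close to $1$, this gives $\|h^{j+1}\|\le2R^{1/2}$. The induction is complete.
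\end{proof}

\section{Conclusion of the proof of Theorem \ref{closed}}\label{conclusion}

\subsection{Approximate periods are close to exact ones}
The constant $\theta$ is now fixed. Let $c>0$ be small. We call $\la\in L^+$ a {\em $\delta$-period} if, with $R=\delta^{-c}$,
$$\|\la\|\le R\quad\text{and}\quad|p\la n-pn|\le\delta\ \text{ for some }n\in\Omega_2(\la)\cap B(R).$$
None of the implied exponents in the next proof depends on $c$. We choose $c$ so small that all the powers of $\delta$ which occur there are less than $R^{-C_0}$.

\begin{proposition}\label{improve}
Let $\kappa=\theta^3/6$. If $\delta$ is small enough, then within distance $\delta^\kappa$ of every $\delta$-period there is a $\delta^2$-period.
\end{proposition}
\begin{proof}
Let $\la$ be a $\delta$-period, and put $R=\delta^{-c}$ and $\tau=\delta^{6/\theta^4}$.

{\em Step 1: a power of $\la$ is near a much better period.} By Corollary \ref{propagate}(1), Proposition \ref{powers} applies with $\sigma=\omega=\delta^\theta$. By Lemma \ref{connect}(1) and Fubini's theorem, there is a moderate $n$ which lies in $\Omega_3(\la^j)$ for at least half of the $j\le R$. Choose a moderate $d\in\D_0$ so that $pnd$ is bounded. For these $j$ the frames $q_j=p\la^jnd$ are bounded. Their base points are within $\rho=\delta^{\theta/2}$ of $\psi(n)$, and their ratios $\Delta$ are $1+O(\delta^{\theta^2/2})$.

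Since $R$ is a fixed negative power of $\tau$, Lemma \ref{pigeon} applies. It gives $j<j'$ and $|v|,|v'|\le\rho$ such that $q_jv$ and $q_{j'}v'$ lie over $\tau$-close points of $K_2$. By Lemmas \ref{distortion}(2) and \ref{match} there is $d'\in\D_0^+$, $d'=1+O(\delta^{\theta^2/2})$, with $|q_jv-q_{j'}v'd'|\le\tau^\theta$. Put $J=j'-j$ and
$$\la'=(\la^{j'}ndv'd')(\la^jndv)^{-1}\in L^+.$$
Then $\la'$ is within $\delta^{\theta^2/3}$ of $\la^J$. By Corollary \ref{propagate}(1),
\begin{equation}\label{fine}
|\psi(\la'n)-\psi(n)|\le\tau^{\theta^2/2}\quad\text{for all moderate }n\in\Omega_2(\la').
\end{equation}

{\em Step 2: extracting the root.} There is $\la_1=h_1u\in L^+$ within $\delta^{\theta^2/4}$ of $\la$ with $\la_1^J=\la'$. Indeed, $h_1$ is the positive $J$-th root of the diagonal part of $\la'$. The $l$-th coordinate of the $N$-part of $\la_1^J$ is $u_l\sum_{i<J}h_{1,l}^{-i}$ plus a polynomial in the earlier coordinates of $u$ and in the entries of the $h_1^{-i}$. This polynomial has bounded degree and a moderate number of terms, and the coefficient of $u_l$ is at least one. So we can solve for $u_1,\dots,u_s$ in turn. Comparing with the same equations for $\la^J$, we lose only a moderate factor.

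At a moderate point of $\Omega_2(\la)\cap\Omega_2(\la_1)$, Lemma \ref{distortion}(2) gives $|p\la_1n-pn|\le\delta^{\theta^2/5}$. By Corollary \ref{propagate}(1), Proposition \ref{powers} applies to $\la_1$ with $\omega=\delta^{\theta^3/5}$ and $\sigma=\omega$.

{\em Step 3: the root is as good as its power.} Suppose that Proposition \ref{powers} applies to $\la_1$ with this $\omega$ and some $\sigma$. By \eqref{fine} and the Remez inequality, $Q_J\prec\tau^{\theta^2/2}+\sigma\omega^{1/3}$. The operator $1+\Tr+\dots+\Tr^{J-1}$ is triangular, with moderate entries and with diagonal entries at least one. So its inverse is moderate, and part (3) of the proposition gives
$$Q_1\prec\tau^{\theta^2/2}+\sigma\omega^{1/4}.$$
By part (2) we may replace $\sigma$ by this number. After a number of repetitions which depends only on $\theta$, we get $\psi(\la_1n)-\psi(n)\prec\tau^{\theta^2/2}$ for all moderate $n\in\Omega_2(\la_1)$.

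{\em Step 4: adjusting the frames.} Fix such an $n$. By Lemma \ref{match} there is $d''\in\D_0^+$ with $d''-1\prec\omega$ and $|p\la_1nd''-pn|\le\tau^{\theta^3/3}$. The element $\la_2=\la_1nd''n^{-1}$ is within $\delta^\kappa$ of $\la$, and $n\in\Omega_2(\la_2)$. By Corollary \ref{propagate}(1), $|p\la_2n'-pn'|\le\tau^{\theta^4/3}=\delta^2$ for all $n'$ in the nonempty set $\Omega_2(\la_2)\cap B(R^2)$. Thus $\la_2$ is a $\delta^2$-period.
\end{proof}

Let $\Lambda$ be the stabilizer of $p$ in $L^+$.

\begin{corollary}\label{exact}
For small $\delta$ every $\delta$-period is within $2\delta^\kappa$ of an element of $\Lambda$.
\end{corollary}
\begin{proof}
Iterating the proposition, we get $\delta^{2^j}$-periods $\la_j$ which converge to some $\la_\infty\in L^+$ within the stated distance. Fix a box $B$ admissible for all of them. By Corollary \ref{propagate}(1), $|p\la_jn-pn|\to0$ uniformly on the sets $\Omega_2(\la_j)\cap B$. Each of these sets fills more than half of $B$. The measurable maps $n\mapsto p\la_jn$ converge in measure on $B$ to $n\mapsto p\la_\infty n$. So $p\la_\infty n=pn$ on a set of positive measure, and $p\la_\infty=p$.
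\end{proof}

\subsection{The periods form a lattice}
Let $\la=uh\in\Lambda$. Then $\la^j=u_jh^j$ with $|u_j|\le e^{Cj}$, and the frame $pu_j=ph^{-j}$ lies over $\pi p$. By Lemma \ref{distortion}(1), $\|h^j\|\le C_\eta e^{C\eta j}$ for every $\eta>0$. Hence $h=1$, so that $\Lambda\subset N$. By Lemma \ref{distortion}(2) the group $\Lambda$ is discrete.

Suppose that it is not a lattice. Then it lies in a proper connected subgroup of $N$ \cite[Chapter II]{Ra}, and therefore in the kernel of a nonzero homomorphism $f:N\to\R$. We may assume that $f(e^{X_i})=1$ for some $i$.

Let $R$ be large. Since $p$ lies over $K_4$, there are at least $R/2$ numbers $t_j\in[-R,R]$ which are $1$-separated and for which $\psi(e^{t_jX_i})\in K_3$. By Lemma \ref{distortion}(1) there are $d_j\in\D_0^+$ with $\|d_j\|\le R^{o(1)}$ such that the frames $q_j=pe^{t_jX_i}d_j$ are bounded. Put $\rho=R^{-1/(4m)}$. At least $R^{1/2}$ of these frames have their base points in one ball of radius $\rho$ and have positive ratios $\Delta$.

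Apply Lemmas \ref{pigeon} and \ref{match} to them, with $\tau=R^{-A}$ for a large constant $A$. We obtain $j\ne j'$, elements
$$u=e^{t_jX_i}d_jvd_j^{-1},\qquad u'=e^{t_{j'}X_i}d_{j'}v'd_{j'}^{-1},\qquad|v|,|v'|\le\rho,$$
with $\psi(u),\psi(u')\in K_2$, and a moderate $h\in\D_0^+$, such that $pu'h-pu\prec\tau^\theta$. Since $\rho\|d_j\|\to0$,
\begin{equation}\label{separated}
|f(u')-f(u)|\ge1-o(1).
\end{equation}
The elements $u$ and $\la=u'hu^{-1}$ are moderate, with an exponent independent of $A$. So for large $A$ the element $\la$ is a $\delta$-period with $\delta=\tau^{\theta/2}$. By Corollary \ref{exact} it is within $2\delta^\kappa$ of some $\la_\infty\in\Lambda\subset\ker f$. Then $h=1+O(\delta^\kappa)$, and the distance from $u'u^{-1}$ to $\la_\infty$ is $\prec\delta^\kappa$. For large $A$ this gives $f(u')-f(u)\to0$, which contradicts \eqref{separated}. This proves Theorem \ref{closed}, and with it the Main Theorem. \qed

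\section{Concluding remarks and some open problems}\label{remarks}

\subsection{The factor of zero entropy}
The Main Theorem says nothing about $Y$ beyond its entropy, and one cannot expect more without progress in the linear case. Let $\nu$ be an ergodic measure of zero entropy for a linear Cartan action on $\T^{k+1}$. Multiply this system by a second Cartan action with Haar measure. After composing the second action with a suitable automorphism of $\Zk$, the $2k+2$ exponents are in general position. The product has positive entropy, and $Y=(\T^{k+1},\nu)$. Thus Corollary \ref{cor-dim} in dimension $2k+2$ would imply that every such $\nu$ is atomic.

When $Y$ is infinite, the theorem allows the groups $\Lambda_x$ to vary from fiber to fiber.

\begin{problem}
Are almost all the groups $\Lambda_x$ conjugate to each other by elements of $L$?
\end{problem}

\subsection{Multiple and proportional exponents}
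Negatively proportional exponents have to be excluded in some form, as a product of two horseshoes shows. The natural remaining case is that of totally non-symplectic measures \cite[Section 8.3]{KKRH}, for which multiple and positively proportional exponents are allowed. Our proof does not cover it. Simplicity enters through the results of \cite{KKRH}, through the fact that $\D_0$ maps boxes to boxes, and through the positivity of the eigenvalues of $\Tr$. With a multiple exponent an approximate period could rotate the transverse directions, and then the operator $1+\Tr+\dots+\Tr^{J-1}$ need not be invertible.

\begin{problem}
Does the Main Theorem hold for all totally non-symplectic measures, with arbitrary finite groups of linear parts and arbitrary automorphisms of $N$?
\end{problem}

\subsection{Regularity}
The theorems of \cite{KKRH} and \cite{KRH2} hold for $C^{1+\theta}$ actions. Lemma \ref{line} uses $r+1$ derivatives, and $r$ depends on the action.

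\begin{problem}
Is the Main Theorem true for $C^{1+\theta}$ actions, or can solenoids occur as fibers in low regularity?
\end{problem}

\end{document}
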